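\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Ham}{\mathrm{Ham}_c}
\newcommand{\R}{\mathbf R}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\hs}{\hat\sigma}

\title[Non-injectivity on non-trapping manifolds]{Non-injectivity of the geodesic and mixed ray transforms on non-trapping manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\geq3$ we construct a smooth non-trapping metric on the closed ball, with strictly convex boundary, whose geodesic X-ray transform has an infinite-dimensional kernel on smooth functions. This disproves the conjecture that the transform is injective on all such manifolds. Every function supported in a certain open set can be made invisible by adding finitely many signed isometric copies of it. On the same manifold the mixed ray transform of $2+2$ tensors and the ray transforms of symmetric tensors of even order are not $s$-injective.
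\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the geometric conditions under which a tensor field can be recovered from its integrals over geodesics. In Euclidean space a compactly supported function is determined by its line integrals. On the round sphere every odd function integrates to zero over all great circles. It has been expected that such a failure requires geodesics that never escape. We show that it does not.

Let $(M,g)$ be a compact Riemannian manifold of dimension $n$ with strictly convex boundary. It is \emph{non-trapping} if every geodesic reaches $\p M$ in finite time, and \emph{simple} if in addition it has no conjugate points. Let $f$ be a tensor field that is symmetric in its first $k$ and in its last $\ell$ indices. Its \emph{mixed ray transform} \cite[Chapter 7]{Sh} is
\[
L_{k,\ell}f(\gamma,\eta)=\int f_{i_1\ldots i_kj_1\ldots j_\ell}(\gamma(t))\,\eta^{i_1}\cdots\eta^{i_k}\dot\gamma^{j_1}\cdots\dot\gamma^{j_\ell}\,dt,
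\]
where $\gamma$ is a maximal unit speed geodesic and $\eta\perp\dot\gamma$ is parallel along $\gamma$. The case $I=L_{0,0}$ is the \emph{geodesic X-ray transform}. The transform $L_{0,2}$ linearizes the lens rigidity problem, and $L_{2,2}$ describes shear waves in weakly anisotropic media \cite{Sh,HSUZ}.

The \emph{natural kernel} consists of the fields $\mathrm d'v+\lambda w$ with $v\in H^1_0$ and $w\in L^2$. Here $\mathrm d'$ is the covariant derivative symmetrized in the last $\ell$ indices, and $\lambda$ is the symmetrized product with $g_{i_1j_1}$. The first term is absent if $\ell=0$, and the second if $k\ell=0$. The transform is \emph{$s$-injective} if it has no other kernel. Positive results include the following.
\begin{itemize}
\item Simple manifolds: functions \cite{Mu,Sh}; all $k,\ell\geq1$ when $n=2$ \cite{HSZ}; $L_{1,1}$ and $L_{2,2}$ for generic metrics when $n=3$ \cite{HSUZ}.
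\item Manifolds with a strictly convex foliation, $n\geq3$: functions \cite{UV}, tensors of order one and two \cite{SUV}, and $L_{1,1}$ \cite{UZ}.
\item Generic metrics with sufficiently many geodesics free of conjugate points \cite{SU}.
\item Non-trapping surfaces: piecewise constant functions \cite{ILS}, and analytic metrics (see \cite[Theorem 7]{JR}).
\end{itemize}
It has been conjectured that $I$ is injective on every non-trapping manifold with strictly convex boundary; see \cite{PSU}, \cite{ILS} and \cite[Section 2]{Sa}. The closest negative result known to us is that singularities can cancel at conjugate points on surfaces \cite{MSU}. This destroys stability but does not produce an element of the kernel.

\subsection*{Main result}

\begin{theorem}\label{main}
For every $n\geq3$ there are a $C^\infty$ metric $g$ on the closed $n$-ball $M$ and a nonempty open set $B\subset M^{int}$ with the following properties.
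\begin{enumerate}
\item $(M,g)$ is non-trapping and $\p M$ is strictly convex.
\item For every $f_0\in C_c^\infty(B)$ there is $f\in C_c^\infty(M^{int})$ such that $f=f_0$ in $B$ and $If=0$.
\end{enumerate}
The function $f$ is a finite signed sum of copies of $f_0$ under fixed local isometries.
\end{theorem}

\begin{theorem}\label{tensor}
Let $(M,g)$ be as in Theorem \ref{main} and let $k,\ell\geq0$ be even. The smooth fields in the kernel of $L_{k,\ell}$ span an infinite-dimensional space modulo the natural kernel. In particular $L_{0,2}$ and $L_{2,2}$ are not $s$-injective.
\end{theorem}

Thus the foliation condition of \cite{UV,SUV} cannot be replaced by the non-trapping condition. Our metrics have conjugate points and are not analytic. We make no claim about surfaces or about the nonlinear lens rigidity problem.

\subsection*{Outline of the proof}
We build a cavity between two smooth mirrors, which are thin layers where the metric contracts sharply. The set $B$ lies inside a mirror. Geodesics that leave $B$ in widely different directions therefore cross the cavity almost parallel to its axis. They bounce between the mirrors and drift sideways.

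In Section \ref{s:exact} we realize a group of maps of these geodesics \emph{exactly} by metrics on a tube. The generators come from the familiar perturbations of the sphere behind Zoll metrics of revolution \cite[Chapter 4]{Be}. In Section \ref{s:local} we show that this group has many elements with prescribed support. We use the commutator technique from the theory of diffeomorphism groups, Banyaga's theorem \cite{Ba}, and approximation by shears as in \cite{Tu,BT}. In Section \ref{s:cavity} we choose an element of the group that makes finitely many signed copies of $f_0$ cancel, while the dynamics stays close to a conjugate of the sideways drift.

The edge of the tube could trap geodesics. In Section \ref{s:metric} we prevent this with two prisms and a transversality argument that needs $n\geq3$. The theorems are proved in Section \ref{s:proof}.

\section{Exact transfer maps}\label{s:exact}

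\subsection{Paraxial coordinates}
Put $d=n-1\geq2$. Let $S^d$ be the equator of the unit sphere $S^n$, let $e_0$ be a pole, and fix $o\in S^d$. We use normal coordinates $y\in\R^d$ on $S^d$ at $o$, with dual coordinates $y^*$. A covector $(y,y^*)$ with $|y^*|<1$ represents the oriented great circle through $y$ with velocity $y^*+(1-|y^*|^2)^{1/2}e_0$. The \emph{central circle} is $(0,0)$. For a small parameter $\delta>0$ we set
\[
x=y/\delta,\qquad p=y^*/\delta,\qquad r=|y^*|_{S^d}/\delta .
\]
Then $r\to|p|$ as $\delta\to0$. The parameter $\delta$ will be chosen last.

A \emph{map} $T$ will be a family of embeddings $T^\delta$, defined on any given compact subset of $\R^{2d}$ for small $\delta$, that converges locally uniformly to a diffeomorphism $T^0$. We say that $T=T'$ on an open set if, on each compact subset of it, $T^\delta=T'^\delta$ \emph{exactly} for all small $\delta$. A map is supported in a closed set if it equals $\Id$ on the complement. Functions of $r$ may depend on $\delta$, provided that they converge in $C^\infty_{loc}$; compact supports are then understood to be uniform. The Hamiltonian flow of $V(p)$ consists of the \emph{shears} $(x,p)\mapsto(x+s\nabla V(p),p)$.

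Let $\iota(x,p)=(x,-p)$, and let $D_m$ move a covector by the distance $\delta m(r)$ along the geodesic flow of $S^d$. Then
\[
D_m^0(x,p)=\Big(x+m(|p|)\frac p{|p|},p\Big),\qquad D_mD_{m'}=D_{m+m'},\qquad \iota D_m\iota=D_{-m}.
\]
A \emph{rotation} will be a finite product of rotations of $S^d$ by angles $\delta s$ in planes containing $o$. Rotations commute exactly with $\iota$ and $D_m$. Their limits are translations of $x$.

We consider metrics on $\R_z\times S^d$ and geodesics with bounded $(x,p)$. A \emph{layer} is a slab $|z-z_0|\leq C\delta$ with metric $dz^2+g_{S^d}+\delta\kappa$, where the coefficients of $\kappa$ in the coordinates $(z,y)$ converge in $C^\infty_{loc}$ as functions of $\zeta=(z-z_0)/\delta$ and $x$. In a layer Hamilton's equations give $dx/d\zeta=O(\delta)$ and $dp/d\zeta=\frac12\nabla_x\kappa_{zz}+O(\delta)$. In the limit the layer therefore acts as the \emph{kick}
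\begin{equation}\label{kick}
(x,p)\mapsto(x,p+\nabla V(x)),\qquad V=\frac12\int\kappa_{zz}\,d\zeta .
\end{equation}
In Fermi coordinates along the central circle the round metric is $\cos^2|y|\,dz^2+g_{S^d}$. In the limit its geodesics satisfy $x''=-x$. A full lap, of length $2\pi$, induces exactly the identity.

\subsection{Lenses and edges}
We describe two ways to modify the metric in one layer of a lap.

A \emph{lens} is a map $D_m$ with $m$ smooth, odd and compactly supported. By Abel's inversion formula there is a radial $u\in C_c^\infty(\R^2)$ whose integral over the lines at distance $r$ from the origin is $m(r)/r$. Write the round metric near the pole as $ds^2+\sin^2s\,g_{S^d}$, put $\varsigma=\delta^{-1}\sin s$, and replace $ds$ by $(1+\delta\varsigma^2u(\varsigma)\cos s)\,ds$. This gives a smooth layer. By Clairaut's relation the angle swept on $S^d$ increases by
\[
2\delta r\int_r^\infty\frac{u(\varsigma)\varsigma\,d\varsigma}{\sqrt{\varsigma^2-r^2}}=\delta m(r).
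\]
Hence the lap induces exactly $D_m$.

Next let $e\in\R^d$ be a unit vector. The points of $S^n$ orthogonal to $o$ and $e$ form a great $(n-2)$-sphere through the pole. Let $s$ be the distance to it and $\phi$ the angle around it, measured from $o$ towards $e$. Take $\alpha\in C_c^\infty([0,c))$, constant near $0$. Near the pole use the metric
\begin{equation}\label{edge}
(1+\delta\alpha(s/\delta))^2ds^2+\sin^2s\,d\phi^2+\cos^2s\,g_{S^{n-2}},\qquad \phi\bmod2\pi(1+\delta\alpha(0)).
\end{equation}
It is smooth, and locally round for $s\geq c\delta$. We identify the outgoing side with the rest of the lap by continuation through $\phi<0$. Let $E_{e,\alpha}$ be the map induced by the lap.

\begin{lemma}\label{l:edge}
The metric \eqref{edge} can be written as a layer. We have $E_{e,\alpha}^{-1}=E_{e,-\alpha}$ and $\iota E_{e,\alpha}\iota=E_{-e,-\alpha}$. The map $E_{e,\alpha}$ equals $\Id$ on $\{e\cdot p<-c\}$. On $\{e\cdot p>c\}$ it equals the rotation by $-2\pi\delta\alpha(0)$ in the plane of $o$ and $e$. Its limit is the time-one flow of $V_\alpha(e\cdot p)$, where
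\[
V_\alpha(l)=-2\int_{|l|}^\infty\alpha(s)\sqrt{1-l^2/s^2}\,ds-2\pi\alpha(0)\max(l,0).
\]
\end{lemma}

\begin{proof}
Rescale $\phi$ to have period $2\pi$. Then \eqref{edge} has the form required of a layer. The Fermi charts on its two sides differ from these coordinates by $\delta$ times a $C^\infty_{loc}$-convergent term in the variables $(\zeta,x)$. Patching them with a cutoff in $\zeta$ proves the first claim. In particular $E_{e,\alpha}$ is smooth and converges to a smooth shear.

Let $L$ be the momentum of $\phi$ and $L'$ the length of the momentum on $S^{n-2}$. They are commuting integrals, $L/\delta\to e\cdot p$, and $L'=O(\delta)$. By separation of variables, for $L\neq0$ the map $E_{e,\alpha}$ is the time-one flow, in the variables $(y,y^*)$, of
\[
-2\delta\int\alpha(s/\delta)\Big(1-\frac{L^2}{\sin^2s}-\frac{L'^2}{\cos^2s}\Big)_+^{1/2}ds-2\pi\delta\alpha(0)\max(L,0).
\]
The first term is minus the change of the radial action. The second accounts for the period of $\phi$. This Hamiltonian is linear in $\alpha$, and $\iota$ is antisymplectic and sends $(L,L')$ to $(-L,L')$. All remaining claims follow for $L\neq0$, and by continuity for $L=0$.
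\end{proof}

An \emph{edge} is a map $E_{e,\alpha}$ conjugated by an isometry of $S^n$ composed of quarter turns along the central circle and of $O(\delta)$ motions whose limits are translations of $\R^{2d}$. It is realized by moving the axis in \eqref{edge}. The limits of edges include the flows of all functions $V_\alpha(e\cdot p-s)$ and $V_\alpha(e\cdot x-s)$. If $\alpha(0)=0$, the edge is supported in the corresponding slab.

A \emph{word} is a finite composition of lenses and edges. Words form a group, which is invariant under conjugation by $\iota$ and by rotations. Using one lap for each letter gives the following.

\begin{lemma}\label{l:real}
Every word $T$ with $k$ letters is the transfer map of a metric $g_T$ on $0\leq z\leq2\pi k$, defined for $x$ in any given bounded set when $\delta$ is small. It equals $\cos^2|y|\,dz^2+g_{S^d}$ outside $k$ layers. The kicks $\nabla V$ of these layers are bounded on $\R^d$.
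\end{lemma}

\section{Localization of words}\label{s:local}

For open $O\subset\R^{2d}$ let $\Ham(O)$ be the group of time-one maps of time-dependent Hamiltonians compactly supported in $O$. We use two theorems of Banyaga \cite{Ba}. First, $\Ham(O)$ is generated by the groups $\Ham(O')$ of balls $O'\subset O$. Second, for a ball the kernel of the Calabi homomorphism, which assigns $\iint H\,dx\,dp\,dt$ to the time-one map of $H$, is a simple group.

\begin{lemma}\label{l:dense}
Every $\varphi\in\Ham(O)$ is a uniform limit of maps $T^0$, where $T$ is a word compactly supported in $O$.
\end{lemma}

\begin{proof}
We first ignore supports. Take $\alpha\geq0$ with $\alpha(0)=0$ and $\alpha\not\equiv0$. Then $V_\alpha$ is nonzero and compactly supported, so its translates span a dense subspace of $C^\infty(\R)$. Limits of words thus approximate, on compact sets, the flows of all functions of $x$ and of all functions of $p$. The Poisson bracket of $e^{ik\cdot x}$ and $e^{il\cdot p}$ is a nonzero multiple of $e^{i(k\cdot x+l\cdot p)}$ if $k\cdot l\neq0$. By the product and commutator formulas for flows, limits of words approximate every element of $\Ham(\R^{2d})$ on compact sets.

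We may assume that $O$ is a ball. Consider the $2d$ independent linear forms
\[
x_1,\ p_1,\ p_1+p_2,\ x_2,\ \ldots,\ p_1+p_d,\ x_d .
\]
For each of them take an edge with profile $s\alpha$, supported in a thin slab on which the form is close to its value at the center of $O$. Let $T$ be their iterated commutator, in this order. It is supported within $O(s)$ of every slab, hence compactly in $O$. The iterated Poisson bracket is a product of nonzero functions of the $2d$ forms. So $T^0\neq\Id$ for small $s>0$.

Let $\mathcal G$ consist of those $\varphi\in\Ham(O)$ that can be approximated by words supported in a fixed compact subset of $O$. It is a subgroup, and it is normal by the first paragraph. For the same reason it contains $[T^0,\psi]$ for all $\psi\in\Ham(O)$. These commutators lie in the Calabi kernel and are not all trivial. Hence $\mathcal G$ contains that kernel. The kernel is uniformly dense in $\Ham(O)$, since every Calabi value is attained in an arbitrarily small ball.
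\end{proof}

\begin{lemma}\label{l:cut}
Let $T$ be a lens or an edge whose limit is the time-one map of the flow $T_s$ of a function $V(p)$. Suppose that $T=\Id$ and $V=0$ on an open set $\Omega$. Let $C$ be compact and $O',O$ open, with $C\subset O'$ and $T_s(O')\subset O$ for $0\leq s\leq1$. Assume that an element of $\Ham(O')$ maps $C$ into $\Omega$, and that $H\in C_c^\infty(O)$ equals $V$ near $\bigcup_sT_s(C)$. Then the time-one map of $H$ is uniformly approximated by limits of words that are compactly supported in $O$ and equal $T$ near $C$.
\end{lemma}

\begin{proof}
Lemma \ref{l:dense} gives a word $h$, compactly supported in $O'$, with $h^0(C)\subset\Omega$. The word $T'=Th^{-1}T^{-1}h$ equals $T$ near $C$ and is supported in $\supp h\cup T^0(\supp h)$. Its limit is the endpoint of the isotopy $\psi_s=T_s(h^0)^{-1}T_{-s}h^0$. This isotopy is generated by $V-V\circ h^0\circ T_{-s}$, which is compactly supported in $O$ and equals $V$ near $T_s(C)$. If $\varphi_s$ is the flow of $H$, it follows that $\psi_1^{-1}\varphi_1\in\Ham(O\setminus C)$. Approximate this map by a word $T''$ from Lemma \ref{l:dense} and take $T'T''$.
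\end{proof}

\section{Cancellation in a cavity}\label{s:cavity}

\subsection{The mirrors}
Fix $0<a<b<1$ and smooth functions $\nu_1,\nu_2$ on $\R$ with $\nu_i'>0$ on $(0,\infty)$ and $\nu_i(\zeta)=\zeta$ for $\zeta\geq1$. We take $\nu_1=a$ on $(-\infty,0]$, and $\nu_2$ even with $\nu_2(0)=b$. Let $\theta$ be smooth and nondecreasing, with $\theta(s)=s$ for $s\leq1/2$ and $\theta(s)=1$ for $s\geq1$. The \emph{mirrors} are the metrics
\[
dz^2+h_i(z)^2g_{S^d},\qquad h_i(z)=\theta\big(\delta\nu_i(z/\delta^2)\big),
\]
on $z\leq\delta$ for $i=1$ and on $|z|\leq\delta$ for $i=2$. The whole manifold will be symmetric about the middle of the second mirror. We fold geodesics along this hypersurface, so that those passing through the second mirror also count as reflected.

In a mirror $r$ is conserved. A geodesic returns from the first mirror if $r>a$, and from the second if $r\neq b$. It is then displaced by $D_{m_i}$, where
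\[
m_i(r)=2\int_{\{\zeta>0,\ \tilde\nu_i>r\}}\frac{r\,d\zeta}{\tilde\nu_i\sqrt{\tilde\nu_i^2-r^2}},\qquad \tilde\nu_i=\theta(\delta\nu_i)/\delta .
\]
These functions are smooth and converge as $\delta\to0$, and $m_2$ is odd near $0$. Uniformly in $\delta$, we have $m_1\to\infty$ as $r\downarrow a$ and $m_2\to\infty$ as $r\to b$. Away from these values their limits are bounded.

Put $\mathcal A=(a,b)\cup(b,\infty)$. We can choose $a<a'<b'<b<b''<1$ so that $m_1>m_2+1$ on $(a,a']$ and $m_2>m_1+1$ on $[b',b'']\setminus\{b\}$. A partition of unity then gives a smooth odd function $m_0$, equal to $r$ for large $r$, such that
\begin{gather}
m_0=-m_2\ \text{ on }[0,a'],\qquad m_0=-m_1\ \text{ on }[b',b''],\label{bands}\\
m_1+m_2+2m_0\geq1\ \text{ on }\mathcal A.\label{drift}
\end{gather}
Define the involutions
\[
\sigma_1=\iota D_{-m_1}\quad(r>a),\qquad \sigma_2=\iota D_{m_2+2m_0}\quad(r\neq b).
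\]
Their meaning is as follows. A \emph{pass} is a geodesic segment joining the two mirrors. We orient it from the first mirror to the second and label it by its initial point $\xi=(x,p)$. Suppose that the transfer map along passes is $D_{m_0}J$. Then two passes joined at the first mirror satisfy $\xi'=\sigma_1\xi$. Two passes joined at the second satisfy $J\xi'=\sigma_2J\xi$.

The goal of this section is the following choice of $J$.

\begin{proposition}\label{p:J}
Let $R_0>2$ and let $A\subset\mathcal A\cap[0,2]$ be compact. There are $R>0$ and $\Theta_1,\Theta_2\in\Ham(\mathcal O)$, where $\mathcal O=\{|x|<R,\ |p|\in\mathcal A\}$, such that $\Theta_i$ commutes with $\sigma_i^0$ and the following holds. For every $\ve>0$ there are a compactly supported word $J$ and finitely many rotations $\tau_j$ and signs $c_j$, with $\tau_1=\Id$ and $c_1=1$, such that:
\begin{enumerate}
\item[(a)] $|J^0-\Theta_2^{-1}\Theta_1|<\ve$ on $\R^{2d}$.
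\item[(b)] The sets $\tau_j^0\{|x|\leq R_0\}$ are disjoint and lie in $\{|x|<R\}$, and $J=\Id$ on each $\tau_j^0\{|x|<R_0,\ |p|<3\}$.
\item[(c)] For small $\delta$, every function $F$ supported in $\{|x|\leq R_0-1,\ r\in A\}$ satisfies
\[
\sum_jc_jF\circ\tau_j^{-1}=(u_1-u_1\circ\sigma_1)+(u_2-u_2\circ\sigma_2)\circ J,
\]
with $u_i$ and $u_i\circ\sigma_i$ supported in a fixed compact subset of $\mathcal O$.
\end{enumerate}
\end{proposition}

\subsection{One copying step}
Choose compact sets $A\subset A_0\subset A_1\subset A_2\subset A_3$ in $\mathcal A\cap(0,3)$, each in the interior of the next. Extend $m_1$ and $m_2+2m_0$ from a neighborhood of $A_3$ to smooth odd functions $\hat m_1,\hat m_2$ supported in $(-5,5)$, with $\Delta=\hat m_1+\hat m_2>0$ on $(0,4]$. Put
\[
\hs_1=\iota D_{-\hat m_1},\qquad\hs_2=\iota D_{\hat m_2},\qquad\Psi=\hs_1\hs_2=D_\Delta .
\]
A \emph{patch} of size $\beta$ is a set $P=\{p:\ ||p|-r_0|\leq\beta,\ |p/|p|-e|\leq\beta\}$ with $r_0\in A_0$ and $|e|=1$.

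\begin{lemma}\label{l:copy}
There is a constant $C$ such that the following holds for all small $\beta$, every patch $P$ of size $\beta$ and every $R'>0$. There are an integer $t$, a vector $q$ with $|q|>4R'$, and a smooth family $\varphi_s\in\Ham(O)$, $0\leq s\leq1$, where
\[
O=\{|x-q|<|q|/2,\ e\cdot p>a/2\},
\]
with these properties.
\begin{enumerate}
\item $\varphi_s$ changes $p$ by at most $C\beta^2$, is a shear on $\{|x-q|\leq R'\}$, and is independent of $s$ on $\{|p|\in A_2\}$. The Hamiltonian of $\varphi_1$ is supported in $\{|p|\in A_3\}$.
\item For every $\ve>0$ there are a rotation $\tau$ with limit $x\mapsto x+q$ and a word $K$, compactly supported in $O$, such that $|K^0-\varphi_0|<\ve$ and
\begin{align}
K\tau&=\Psi^t&&\text{on }\{|x|<R',\ p\in P^{int}\},\label{K1}\\
K\Psi&=\Psi K&&\text{on }\{|x-q|<R',\ |p|<4\}.\label{K2}
\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
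\emph{The family $\varphi_s$.} Let $\Delta_0>0$ be the limit of $\Delta(r_0)$, and put $q=t\Delta_0e$ with $t$ large. Choose an even $G\in C_c^\infty(\R)$ such that on $[a/2,9]$
\[
G(r)=\Delta_0r+\chi_0\Big(\frac{r-r_0}\beta\Big)\int_{r_0}^r(\Delta-\Delta_0),
\]
where $\chi_0$ is a fixed cutoff equal to $1$ on $[-1,1]$. Let $S$ be the sector $\{3a/4\leq|p|\leq7,\ |p/|p|-e|\leq2\beta\}$. Take a cutoff $\chi(p)$ equal to $1$ near $S$, supported in $\{2a/3<|p|<8,\ |p/|p|-e|<3\beta\}$, with $|\nabla\chi|\leq C/\beta$. Let $\vartheta=1$ near $A_2$ with $\supp\vartheta\subset A_3$. Let $\chi_1=1$ near the ball of radius $1/3$, with support in the open ball of radius $1/2$. Define $\varphi_s$ as the time-one map of
\[
H_s=t\,\chi_1\Big(\frac{x-q}{|q|}\Big)\chi(p)\big(1-s+s\vartheta(|p|)\big)\big(G(|p|)-\Delta_0\,e\cdot p\big),
\]
with $G$ replaced by its limit. On $\supp\chi$ the last factor is $O(\beta^2)$ and its gradient is $O(\beta)$. So $|\p_xH_s|\leq C\beta^2$ and $|\p_pH_s|\leq C\beta|q|$. For small $\beta$ this proves (1), and $\varphi_s$ is a shear on $\{|x-q|\leq|q|/4\}$.

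\emph{The identity \eqref{K1}.} Take a unit vector $e'\perp e$ and put $e_\pm=(e\pm e')/\sqrt2$. Split $H_0$ into three terms according to
\[
t\big(G(|p|)-\Delta_0\,e\cdot p\big)=tG(|p|)-\frac{|q|}{\sqrt2}\,e_+\cdot p-\frac{|q|}{\sqrt2}\,e_-\cdot p .
\]
By the product formula, $\varphi_0$ is uniformly close to the $N$th power of the product of their time-$1/N$ flows. We apply Lemma \ref{l:cut} to each of the $3N$ factors in turn. The compact set is the current image of $C_0=\{|x-q|\leq|q|/5\}\times S$, and the open sets are $O\cap\{e\cdot p>3a/5\}$ and its subset $O'$ where $|x-q|<|q|/3$.

For the first term we use the lens $D_{tG'/N}$. For the other two we use edges $E_{e_\pm,\alpha}$ with $c=a/10$, which are rotations over $S$. Translating $p$ by a large multiple of $e$ or $\mp e'$ moves the compact set, within $O'$, to where the letter is the identity. So the lemma applies for large $N$.

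Rotations commute with lenses. We thus obtain a word $K_0$, compactly supported in $O\cap\{e\cdot p>3a/5\}$, whose limit is as close to $\varphi_0$ as we wish, with
\begin{equation}\label{K0}
K_0=D_{tG'}\,\tau^{-1}\quad\text{near }C_0 .
\end{equation}
Here $\tau$ is a rotation with limit $x\mapsto x+q$. Since $G'=\Delta$ on $P$, the word $K_0$ satisfies \eqref{K1}.

\emph{The identity \eqref{K2}.} Put $E=\Psi^{-1}K_0^{-1}\Psi K_0$ and consider it on $\{|x-q|<|q|/6\}$. There $E^0$ is as close to $\Id$ as we wish, because shears commute. Moreover $E=\Id$ unless $p$ lies in
\[
Z=\{e\cdot p\geq3a/5,\ |p|\leq6\}\setminus S^{int}.
\]
Indeed, $K_0=\Id$ where $e\cdot p<3a/5$, $\Psi=\Id$ where $|p|>5$, and \eqref{K0} commutes with $\Psi$.

The set $Z$ lies in an embedded closed ball in the connected manifold $Y=\{e\cdot p>a/2\}\setminus P$. To see this, slide $P$ into $\{|p|>6\}$ by an isotopy supported in $S^{int}$, and pull back a small convex neighborhood of $\{e\cdot p\geq3a/5,\ |p|\leq6\}$. Hence a compactly supported isotopy of $Y$ moves $Z$ out of $\{|p|\leq5\}$. Take the cotangent lift of its inverse, with fiber variable $x-q$, cut off its Hamiltonian, and apply Lemma \ref{l:dense}. We get a word $h$, compactly supported in $\R^d\times Y$, whose limit maps
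\[
C_1=\{|x-q|\leq R'+1,\ |p|\leq5\}
\]
into the complement of $\R^d\times Z$. On $\supp h$ the distance $|x-q|$ is bounded independently of $t$. We choose $t$ large, then $h$, and then the accuracy of $K_0$.

The word $E'=Eh^{-1}E^{-1}h$ equals $E$ near $C_1$. Its limit is uniformly close to $\Id$, and it is supported in a small neighborhood of $\supp h$. Since $\Delta>0$ on $[a/2,4]$, there is $N'$, independent of $t$ and of the accuracy, such that $\Psi^{-N'}$ maps $C_2=\{|x-q|\leq R',\ |p|\leq4\}$ off that neighborhood. Put
\[
K=K_0W,\qquad W=(\Psi E')^{N'}\Psi^{-N'} .
\]
The word $W$ is a product of $N'$ conjugates of $E'$ by powers of $\Psi$. So $W^0$ is close to $\Id$, and $W$ is compactly supported in $O\cap(\R^d\times Y)$. In particular \eqref{K1} persists. Near $C_2$ we have
\[
W\Psi=\Psi E'W=\Psi EW=K_0^{-1}\Psi K_0W,
\]
which is \eqref{K2}.
\end{proof}

\subsection{Proof of Proposition \ref{p:J}}
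Fix $\beta$ so that $10C\beta^2$ is smaller than the distance from each $A_i$ to the complement of $A_{i+1}$. Choose finitely many patches of size $\beta$ such that the concentric patches of size $\beta/2$ cover $\{|p|\in A_0\}$. We treat them one after another.

At each stage we have rotations $\tau_j$, signs $c_j$, and compactly supported words $\Lambda_1,\Lambda_2$ with $\Lambda_i\hs_i=\hs_i\Lambda_i$. For $F$ as in (c), put $\Phi=\sum c_jF\circ\tau_j^{-1}$. We maintain an identity
\begin{equation}\label{ind}
\Phi\circ\Lambda_1^{-1}=F'+\sum_{i=1}^2(v_i-v_i\circ\hs_i),
\end{equation}
where $F'$ vanishes over the half-size patches treated so far. All terms are supported in $\{|p|\in A_0\}$, in a range of $x$ that is independent of $F$ and of the accuracy of the words. Initially $\Lambda_i=\Id$, $\Phi=F'=F$ and $v_i=0$.

Let $P$ be the next patch. Choose $R'>10\sup(|\hat m_1|+|\hat m_2|)$ so large that the supports of the $\Lambda_i$ and of the terms of \eqref{ind}, and the sets $\tau_j^0\{|x|\leq R_0+1\}$, lie in $\{|x|<R'/2\}$. Apply Lemma \ref{l:copy}. The words $K$ and $\hs_iK\hs_i$ are supported in opposite half-spaces of $p$. So their product $K_i=K\hs_iK\hs_i$ commutes with $\hs_i$. By \eqref{K2},
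\begin{equation}\label{equal}
K_1=K_2\quad\text{on }\{|x-q|<R'/2,\ |p|<4\}.
\end{equation}
We add the rotations $\tau\tau_j$ with signs $-c_j$, and replace
\begin{equation}\label{rec}
\Lambda_i\quad\text{by}\quad K_i\,\Lambda_i\,(\tau\Lambda_i\tau^{-1}).
\end{equation}
The new word commutes with $\hs_i$. It equals $\Lambda_i$ on $\{|x|<R'/2\}$, and $K_i\tau\Lambda_i\tau^{-1}$ on the translate of this set by $q$.

The new left side of \eqref{ind} is therefore the old one minus its push-forward by $K_1\tau$. This push-forward preserves the form of the terms $v_i-v_i\circ\hs_i$, since by \eqref{equal} we may compute it with $K_i\tau$. Let $F''$ be the restriction of $F'$ to the concentric patch of size $3\beta/4$. By \eqref{K1} it contributes $F''-F''\circ\Psi^{-t}$. As $\Psi=\hs_1\hs_2$, this is a telescoping sum of terms $v-v\circ\hs_i$.

The new $F'$ is $F'-F''$ minus its push-forward. On the supports involved, $K_1\tau$ is as close to a shear as we wish, so it changes $p$ arbitrarily little. There are finitely many steps. Hence \eqref{ind} and its support conditions persist if all words are accurate enough and $\delta$ is small. After the last step $F'=0$. By \eqref{equal} and induction, we also have $\Lambda_1=\Lambda_2$ on each $\tau_j^0\{|x|<R_0,\ |p|<3\}$.

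Now run the recursion \eqref{rec} at $\delta=0$ with $\varphi_s$ in place of $K$. This gives compactly supported Hamiltonian maps $\Lambda_{i,s}$, independent of the accuracy, and $\Lambda_i^0$ approximates $\Lambda_{i,0}$. Each $\Lambda_{i,s}$ changes $p$ by at most $C\beta^2$, since the factor $K_i$ in \eqref{rec} becomes a shear on the supports of the other factors. Thus $J_s=\Lambda_{2,s}^{-1}\Lambda_{1,s}$ is independent of $s$ near $\{|p|\in A_1\}$. Near $\tau_j^0\{|x|\leq R_0\}$ the maps $\Lambda_{1,s}$ and $\Lambda_{2,s}$ are the same shear, so $J_s=\Id$ there.

Let $\Sigma$ be the union of these closed sets. The compactly supported Hamiltonian of the isotopy $J_0^{-1}J_s$ is locally constant near $\Sigma$. It vanishes there, because $\Sigma$ is connected and unbounded. By Lemma \ref{l:dense} we can approximate $J_0^{-1}J_1$ by a word $T$ compactly supported off $\Sigma$. Put
\[
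J=\Lambda_2^{-1}\Lambda_1T,\qquad\Theta_i=\Lambda_{i,1},\qquad u_i=v_i\circ\Lambda_i .
\]
The maps $\Theta_i$ are supported where $|p|\in A_3$, so they commute with $\sigma_i^0$. Statements (a) and (b) follow for large $R$. The functions $v_i\circ\Lambda_j$ and $v_i\circ\hs_i\circ\Lambda_j$ are supported where $|p|\in A_1$, and there $T=\Id$ and $\hs_i=\sigma_i$. Composing \eqref{ind} with $\Lambda_1$ gives (c). \qed

\section{The non-trapping metric}\label{s:metric}

\subsection{Definition of the metric}
Take the objects of Proposition \ref{p:J}, with $R_0$ and $A$ to be specified in Section \ref{s:proof}. Enlarge $R$ so that $D_{m_0}^0$ maps the bounded sets in (b) and (c), and the supports of the $\Theta_i$, into $\{|x|<R\}$. The remaining choices are made in this order: $\ve$ and hence $J$; a potential $U$; a large width $\rho$; and finally $\delta$. Put $Q=\rho^2$ and write $p=(p_1,p')$.

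On $\R_z\times\{|x|<4Q\}$ we place the following pieces one after another.
\begin{enumerate}
\item The first mirror.
\item A \emph{prism}, that is, a layer $(1+2\delta\chi_2(\zeta)V(x))\,dz^2+g_{S^d}$, where $\chi_2\geq0$ is a bump function with integral $1$.
\item A section of length $1$ with metric $(1-2\delta^2\rho^2U(z,x/\rho))\,dz^2+g_{S^d}$. Here $U$ is smooth and compactly supported in $\{1/3\leq z\leq2/3,\ |x|\geq1/10\}$.
\item The \emph{guide}, with metric $g_*+\chi_3(x/\rho)(g_T-g_*)$. Here $g_*=dz^2+g_{S^d}$, the metric $g_T$ comes from Lemma \ref{l:real}, and $\chi_3\in C_c^\infty(\R^d)$ equals $1$ on the unit ball.
\item A second prism, equal to the first.
\item The second mirror.
\end{enumerate}
We continue by symmetry about the middle of the second mirror.

At each end we join $g_T$ to $g_*$ by a warped metric $dz^2+h^2g_{S^d}$, where $h$ passes from the cosine of the latitude to $1$ over a distance $\delta$. We patch the polar and Fermi coordinates over the same distance. These junctions are layers with zero kick. Before the cutoffs, $U$ and $V$ are introduced, the transfer map between the mirrors is thus $D_{w_2}TD_{w_1}$, where $w_1\to r$ and $w_2\to0$. We choose
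\[
T=D_{\chi_4(m_0-w_2)}\,J\,D_{-\chi_4w_1},
\]
with an even cutoff $\chi_4(r)$ equal to $1$ on a large interval. Then this transfer map is exactly $D_{m_0}J$ on a compact set as large as we need. Its limit is $D_{m_0}^0J^0$ on all of $\R^{2d}$.

The potential of the prisms is
\[
V(x)=\phi(x_1)\,\mu(|x|),
\]
with $\phi$ and $\mu$ smooth and nondecreasing. We take $\phi(x_1)=x_1$ for $x_1\geq-Q+2$, and $\phi$ constant for $x_1\leq-Q+1$. On $[0,2R]$ the function $\mu$ is fixed now: it vanishes exactly on $[0,R]$ and equals $1$ near $2R$. We continue it so that
\[
\mu(s)=3C_1\rho\quad\text{for }s\geq\sqrt\rho,\qquad s\mu'(s)=O(\rho/\log\rho).
\]
The constant $C_1$ is chosen below and is independent of $\rho$. Then $\p_1V\geq0$ everywhere, and
\begin{equation}\label{V}
\p_1V\geq\mu(|x|)\ \text{ for }x_1\geq-Q+2,\qquad \sup|\nabla_{x'}V|=o(\rho).
\end{equation}

\subsection{The limit system}
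Let $\delta\to0$. Between the prisms a geodesic converges to a solution of
\[
x''=-\rho\,(\nabla\widetilde U)(z,x/\rho),\qquad0\leq z\leq z_1=1+2\pi k,
\]
interrupted by finitely many kicks. Here $\widetilde U=U$ for $z<1$ and $\widetilde U=\chi_3(x)|x|^2/2$ for $z>1$. By \eqref{kick} and Lemma \ref{l:real}, the kicks have the form $\nabla(\chi_3(x/\rho)V_j(x))$ with $\nabla V_j$ bounded. So they are bounded independently of $\rho$.

At a mirror the point $(x,p)$ receives the kick $\nabla V$, then the displacement $D^0_{m_i}$, and then another kick $\nabla V$. This requires $|p|>a$ in the first mirror and $|p|\neq b$ in the second. An \emph{orbit} is a doubly infinite sequence of such passes and reflections. In this subsection $p$ is always the momentum in the direction of travel.

Call a nonzero solution of $x''=-\nabla\widetilde U(z,x)$ with $x(0)=x(z_1)=0$ a \emph{stray ray}, and put $p=dx/dz$.

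\begin{lemma}\label{l:stray}
One can choose $U$ so that any two stray rays $x,\tilde x$, equal or not, satisfy $p'+\tilde p'\neq0$ at $z=0$ and at $z=z_1$.
\end{lemma}

\begin{proof}
If $U=0$, $x(0)=0$ and $|p(0)|\leq1/2$, then $x(z_1)=p(0)$. For $U$ small in $C^2$, all stray rays therefore have $1/2\leq|p(0)|\leq C$, with a fixed $C$. For $1/3<z<2/3$ such a solution lies in $\{1/10<|x|<C\}$, and two different ones have different positions. By varying $U$ in this region we can produce arbitrary independent first variations of their data $(x(z_1),p(z_1))$.

Fix one end. For $x\neq\tilde x$, the conditions $x(z_1)=\tilde x(z_1)=0$ and $p'+\tilde p'=0$ are $3d-1$ equations. They are independent as functions of $U$ and of the $2d$ components of the initial momenta. For $x=\tilde x$ we have $2d-1$ independent equations and $d$ components. Since $d\geq2$, the equations outnumber the components in both cases. By the parametric transversality theorem they have no solution for a residual set of small smooth $U$.
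\end{proof}

\begin{lemma}\label{l:orbit}
If $\ve$ is small, $U$ is as in Lemma \ref{l:stray}, and $\rho$ is large, then no orbit stays in $\{|x|\leq3Q\}$.
\end{lemma}

\begin{proof}
Suppose that there is such an orbit.

\emph{Step 1.} Between the prisms $p$ changes by at most $C_0\rho$, and only if the pass meets $\{|x|\leq C_0\rho\}$. Here $C_0$ is independent of $\rho$. Put $C_1=10C_0$. We claim that $|p_1|\leq C_1\rho$ along the orbit.

The prisms do not decrease $p_1$. While $p_1\geq5C_0\rho$, the coordinate $x_1$ increases, by at least $5C_0\rho$ in each full pass. So at most three further passes can decrease $p_1$. Hence if $p_1>C_1\rho$ at some moment, then $x_1\to\infty$. Reversing time excludes $p_1<-C_1\rho$, and the claim follows.

A kick with $\p_1V\geq3C_1\rho$ is therefore impossible. By \eqref{V}, every crossing of a prism is either \emph{near}, with $|x|\leq\sqrt\rho$, or \emph{far}, with $x_1\leq-Q+2$. A pass changes $x_1$ by $O(\rho)$, so its two ends are both near or both far. Far passes are straight lines.

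\emph{Step 2.} For large $\rho$ every near pass stays in $\{|x|<\rho/10\}$. Otherwise, divide $(x,p)$ by $\rho$ and let $\rho\to\infty$ along a sequence. The offending passes, oriented from the first mirror to the second, converge to a stray ray. By Lemma \ref{l:stray} it has $p'\neq0$ at both ends. By \eqref{V}, the prisms do not change $p'/\rho$ in the limit. The next reflection thus has large $|p|$ and bounded displacement, and the next pass is near as well. Its limit is a stray ray with $\tilde p'=-p'$ at the common end, because the two passes are traversed in opposite directions. This contradicts Lemma \ref{l:stray}.

\emph{Step 3.} Between the prisms, near passes are now governed by $D_{m_0}^0J^0$. Change coordinates by $\Theta_1$ at the first mirror and by $D^0_{m_0}\Theta_2D^0_{-m_0}$ at the second, conjugating by $\iota$ for the reverse direction of travel. The reflections are unchanged, since $\Theta_i$ commutes with $\sigma_i^0$. The prisms are unchanged, since $V=0$ for $|x|\leq R$. By Proposition \ref{p:J}(a), a near pass in either direction becomes $D_{m_0}^0$ up to a uniform error $\ve'$, which tends to zero with $\ve$.

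The $m_i$ are continuous with values in $[0,\infty]$, and $m_0=r$ for large $r$. By \eqref{drift}, as long as $p$ stays close to its initial value, each round trip advances $x$ by at least $1/2$ in that direction. So there are $N$ and $\ve_0>0$ with the following property. If all kicks and errors are at most $\ve_0$, the ends of $N$ consecutive near passes cannot all lie in $\{|x|\leq2R\}$. Choose $0<\ve_1<a/8$ so that $\mu(|x|)\leq\ve_1$ implies $|x|\leq2R$ and $|\nabla V|\leq\ve_0$. These constants do not depend on $\ve$, $U$ or $\rho$. We fix $\ve$ so that $\ve'\leq\min(\ve_0,\ve_1/(2N))$.

Suppose that there are infinitely many near passes in the future, and start from one of them. If the kicks during $N$ consecutive passes add more than $\ve_1$ to $p_1$, then $p_1$ gains at least $\ve_1/2$. Otherwise, within these passes, a reflection carries the orbit from $\{|x|\leq2R\}$ to the far region. So long a displacement has $|p|\geq a/2$ and $p_1\leq-|p|/4$. The reflection that brings the orbit back has $p_1>0$. So again $p_1$ gains at least $\ve_1/2$. Far passes never decrease $p_1$. Hence $p_1$ is unbounded, contrary to Step 1.

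Thus all late passes are far. Then $p'$ is constant and $p_1$ is monotone and bounded. So $p$ converges to a vector of length at least $a$, and $x$ is unbounded. This is a contradiction.
\end{proof}

\subsection{The boundary and the absence of trapping}
Let $\varrho(y)$ be half the squared distance on $S^d$ from the point $x=(-Q,0,\ldots,0)$. Measure $z$ from the hypersurface of symmetry. Let $h(z)$ be the warping factor in the mirrors, extended by $1$ between them. For constants $\Gamma,\epsilon>0$ put
\[
\psi(z)=\int_0^z\frac{\sinh(\Gamma s)}{h(s)^2}\,ds,\qquad M=\{\varrho+\epsilon\psi\leq2Q^2\delta^2\}.
\]
This is a closed ball, and $|x|\leq3Q$ on it.

\begin{proposition}\label{p:M}
For all small $\delta$ one can choose $\Gamma$ and $\epsilon$ so that $M$ is non-trapping and has strictly convex boundary. Moreover $M^{int}$ contains all points with $|x|\leq Q/2$ outside the two ends where $h=\delta a$.
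\end{proposition}

\begin{proof}
The last claim holds for small $\epsilon$. Near $\p M$ the metric then has the form $\mathcal N^2dz^2+h^2g_{S^d}$, with $\mathcal N=1$ outside the prisms. In the prisms $\mathcal N$ is nondecreasing in $x_1$, independent of $x'$, and independent of $x_1$ for $x_1\leq-Q+1$. So $\langle d\varrho,d_y\mathcal N\rangle\geq0$ near $\p M$ if $\delta$ is small. Let $X$ be the geodesic vector field. Then
\begin{align*}
X(h^2X\varrho)&=h^{-2}\,\mathrm{Hess}\,\varrho\,(y^*,y^*)+\mathcal N\dot z^2\langle d\varrho,d_y\mathcal N\rangle\geq\tfrac12|y^*|^2,\\
X(h^2X\psi)&=\Gamma\cosh(\Gamma z)\,\dot z^2+\sinh(\Gamma z)\,\ddot z .
\end{align*}
We have $|\ddot z|\leq C_\delta(\dot z^2+|y^*|^2)$, and $\ddot z=0$ in the two ends. Take $\Gamma>C_\delta$ and then $\epsilon$ small. Then $X(h^2X(\varrho+\epsilon\psi))>0$ on unit vectors over $\p M$. For tangent vectors this is strict convexity.

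Suppose that $M$ is trapping for a sequence $\delta\to0$. By compactness each such $M$ contains a complete geodesic. We first show that $|y^*|\leq C\delta$ along it, with $C$ independent of $\delta$.

In the mirrors $y$ follows a geodesic of $S^d$ and $y^*$ is parallel. Between them $\dot y=y^*+O(\delta)$. There the derivative of $y^*$ is $O(1)$ in the layers and $O(\delta)$ elsewhere. Suppose that $|y^*|=C\delta$ at some moment, with $C$ large, and follow the geodesic until $y$ has traveled the distance $5Q\delta$. As long as $y^*$ changes by less than $C\delta/10$, the time spent between the mirrors is at most $10Q/C<1$. If $C\delta\geq1/2$, this time is $O(\delta)$. If $C\delta<1/2$, then $|\dot z|\geq1/2$ between the mirrors, so each layer is crossed at most twice, in time $O(\delta)$. In both cases $y^*$ changes by $O(\delta)$, uniformly in $C$. For large $C$ the curve $y$ is almost straight and leaves the ball $\{\varrho\leq2Q^2\delta^2\}$. This proves the bound.

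The geodesic cannot stay in a mirror forever. It would leave $M$ sideways if $r>0$, and vertically if $r=0$. So it consists of a doubly infinite sequence of passes and reflections with bounded $(x,p)$. The displacements in the mirrors are at most $4Q$. Hence $r$ stays above and away from $a$ in the first mirror, and away from $b$ in the second. A diagonal subsequence converges to an orbit in $\{|x|\leq3Q\}$. This contradicts Lemma \ref{l:orbit}.
\end{proof}

\section{Non-injectivity of the transforms}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{main}]
The two mirrors have the same metric where $|z|\geq\delta^2$ on the side facing the guide, with $z$ the coordinate of Section \ref{s:cavity}. Let
\[
B=\{|x|<1,\ \delta^2<z<2\delta^2\}
\]
in the first mirror. Let $f_1$ equal $f_0$ on $B$ and $-f_0$ on the corresponding set in the second mirror. Extend it by zero, and evenly across the hypersurface of symmetry. Rotations are isometries of the mirrors. We put
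\[
f=\sum_jc_j\,f_1\circ\tau_j^{-1}.
\]

Choose a partition of unity $\omega_1+\omega_2+\omega_3=1$ in $r\geq0$. We take $\omega_1=1$ near $[0,a]$ with support in $[0,a')$, and $\omega_2=1$ near $b$ with support in $(b',b'')$. A geodesic with $r<1$ crosses the slab $\delta^2<z<2\delta^2$ without turning. Let $H(\xi)$ be the integral of $f_0$ over the crossing that leaves the mirror at $\xi$. Let $F_1(\xi)$ be $\omega_3(r)$ times the integral of $f_1$ over the entire visit to the first mirror that ends at $\xi$. Define $F_2(\xi)$ in the same way for the visit to the second mirror that starts at $D_{m_0}\xi$.

The functions $F_i$ are supported where $r\in A:=\supp\omega_3\cap[0,2]$. Put
\begin{equation}\label{Phi}
\Phi=(\omega_1+\omega_2)\,(H-H\circ\iota D_{m_0})+\tfrac12(F_1+F_2).
\end{equation}
There is $R_0>2$, depending only on the mirrors, $m_0$ and the $\omega_i$, such that every term here is supported in $\{|x|\leq R_0-1\}$. We use these $R_0$ and $A$ in Proposition \ref{p:J}, and let $(M,g)$ be given by Proposition \ref{p:M}. This proves (1). By Proposition \ref{p:J}(b), $f\in C_c^\infty(M^{int})$ and $f=f_0$ in $B$.

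Let $\gamma$ be a maximal geodesic of $M$. For a function $u$ let $\langle u\rangle$ be the finite sum of $u$ over the labels of the passes of $\gamma$. All labels that matter below lie in a compact set independent of $\rho$ and $f_0$. For large $\rho$ and small $\delta$ the corresponding passes lie in $M$, stay in $\{|x|<\rho/10\}$, and cross the prisms where $V=0$. Their transfer map is therefore exactly $D_{m_0}J$. Pairing the passes that are joined at a mirror gives
\begin{equation}\label{pair}
\langle u-u\circ\sigma_1\rangle=0,\qquad\langle(u-u\circ\sigma_2)\circ J\rangle=0
\end{equation}
for all functions $u$ used below.

Split the integral of $f$ over each visit to a mirror by means of the $\omega_i$. For $\omega_1$ and $\omega_2$, assign each crossing of the slab to the adjacent pass. For $\omega_3$, assign half of the visit to each of its two passes. Integrals of functions do not depend on orientation, and $J=\Id$ on the sets in Proposition \ref{p:J}(b). Hence
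\[
If(\gamma)=\sum_jc_j\langle\Phi\circ\tau_j^{-1}\rangle .
\]
By \eqref{bands}, $\iota D_{m_0}=\sigma_2$ on $\supp\omega_1$ and $\iota D_{m_0}=\sigma_1$ on $\supp\omega_2$. So the first term of \eqref{Phi} contributes zero for each $j$, by \eqref{pair}. The second term contributes zero after summation over $j$, by Proposition \ref{p:J}(c) and \eqref{pair}. Thus $If(\gamma)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tensor}]
For $f$ as above put $\mathbf f=f\,g^{k/2}\otimes g^{\ell/2}$, where the powers are symmetrized. Then $L_{k,\ell}\mathbf f(\gamma,\eta)=|\eta|^kIf(\gamma)=0$.

The natural kernel $\mathcal K$ is closed in $L^2$, since it is the orthogonal complement of the trace-free solenoidal fields \cite[Theorem 3.3.2 and Lemma 7.2.1]{Sh}. So $f_0\mapsto\mathbf f$ extends to a continuous map from $L^2(B)$ to $L^2/\mathcal K$. By density it suffices to show that this extension has infinite rank.

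In a small flow box in $B$ take a unit vector field $Y$ whose integral curves are geodesics, and a unit field $\eta\perp Y$ parallel along them. If $\mathbf f=\mathrm d'v+\lambda w$, then $f_0=Yu$ in the box, where $u=v(\eta,\ldots,\eta,Y,\ldots,Y)\in H^1$. Suppose also that $Yf_0=0$ in the box, and let $\phi_s$ be the flow of $Y$. Then locally $sf_0=u\circ\phi_s-u$, so $f_0\in H^1_{loc}$ there. The $Y$-invariant $L^2$ functions on the box form an infinite-dimensional space modulo $H^1_{loc}$. Hence the rank is infinite.
\end{proof}

\end{document}
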